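# Sparse Control of Coin-Flipping Protocols in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study collective coin flipping by $n$ parties against an adversary that corrupts parties adaptively, without seeing their next messages. It is known that $\tilde O(\sqrt n)$ corruptions force one of the outcomes of any protocol, but the known general attacks are inefficient, even when each party speaks once. We regard the number of corruptions as an $L^0$ control cost, pass to an equivalent $L^1$ problem, and derive the attack from a Bellman equation. The number of policy iterations needed for this equation depends only on the target error $\varepsilon$. Given a sampler for honest messages, the resulting adversary corrupts $O(\sqrt{n\log(1/\varepsilon)})$ parties, forces an outcome with probability $1-\varepsilon$, and runs in polynomial time for every fixed $\varepsilon$. As a consequence, efficient broadcast protocols that resist $\omega(\sqrt n)$ adaptive corruptions exist if and only if one-way functions exist.

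**Keywords:** sparsity, dynamic programming, policy iteration, collective coin flipping, one-way functions

## 1 Introduction

This work concerns the computational cost of steering a random process through few of its inputs. The process is a *collective coin-flipping protocol*: $n$ parties take turns broadcasting messages, and the transcript determines a bit. An *adaptive* adversary watches the execution and may take over a party, whose later messages it then chooses. It pays for the number of parties taken over, however much it alters their messages. It therefore faces a sparse control problem.

*Literature review:* Ben-Or and Linial [2] showed that majority resists $O(\sqrt n)$ adaptive corruptions, and conjectured that no protocol does better. For parties that speak once, this was proved for one-bit messages in [17]. It was extended, up to logarithmic factors, to symmetric protocols in [11] and to arbitrary messages in [16].

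The closest work to ours is that of Haitner and Karidi-Heller [12], who treat all protocols. Their adversary corrupts $\tilde O(\sqrt n)$ parties and forces an outcome with error about $1/\log\log n$. They ask whether the error can be made $2^{-\mathrm{polylog}(n)}$. Their adversary is computationally unbounded, and can be made efficient only under an additional robustness condition on the protocol. As they point out, the attack in [16] is also inefficient.

Polynomial-time attacks are known when each party speaks once and the adversary is *strongly* adaptive, meaning that it sees a message before deciding to replace it [9, 10]. See [8] for an application of these tools to Byzantine agreement. To our knowledge, for ordinary adaptive corruption it has remained open whether a public-coin protocol can beat majority against efficient adversaries. It has also remained open whether beating majority requires cryptography. One-way functions are necessary against a dishonest majority [3], whereas no assumption is needed against $(1/2-\delta)n$ static corruptions [5].

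*Contribution:* We settle both questions. For any protocol of size $N$ whose honest messages can be sampled, we force one of the outcomes with probability $1-\varepsilon$, using

$$32\sqrt{n\log(2/\varepsilon)}\ \text{ corruptions and time }\ (N/\varepsilon)^{O(\log^2(1/\varepsilon))}$$

(Theorem 3). The number of corruptions has the optimal order, and the time is polynomial for fixed $\varepsilon$. The choice $\varepsilon=2^{-\mathrm{polylog}(n)}$ gives the error asked for in [12], in quasi-polynomial time. We then show that resisting $\omega(\sqrt n)$ adaptive corruptions is equivalent to the existence of one-way functions (Theorem 4).

Our $L^0$ formulation of the problem follows the approach of Ito, Ikeda and Kashima [15] to sparse stochastic control. There, an $L^0$ cost is replaced by an $L^1$ cost without changing the value, and a feedback map is read off from a value function. We prove a similar equivalence for corruption (Theorem 1) and bound the $L^1$ cost by a running cost that does not depend on who is corrupted. This leads to a scalar Bellman equation, for which $O(\log(1/\varepsilon))$ policy iterations suffice however long the protocol is (Theorem 2).

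Several other ideas are borrowed. Corrupting parties at random and altering their messages gently comes from [12], and multiplicative potentials appear in [10]. Policy iteration is a Newton method [19]. Moving the terminal condition in small steps, while controlling the remaining quadratic variation, follows Tevzadze [20]. Nested simulation of bounded depth is used in [3, 6].

The following example shows why the honest conditional mean, which guides the earlier efficient attacks, is insufficient here.

**Example 1.** Party 1 announces a uniform bit $a$. Each other party raises a flag with probability $\log(3/2)/(n-1)$. The output is $a$ if no flag is raised, and $1-a$ otherwise. The mean output is about $2/3$ given $a=1$, and about $1/3$ given $a=0$. An adversary that wants the output 1 and follows the mean chooses $a=1$. It then cannot prevent the flags with $o(n)$ corruptions, and succeeds with probability $2/3+o(1)$ at best. The right attack chooses $a=0$ and raises a flag. ◁

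*Organization:* Section 2 fixes notation, and Section 3 states the problem. Section 4 proves the $L^0$–$L^1$ equivalence and analyzes the Bellman equation. Section 5 gives the attack and its cryptographic consequence. Section 6 concludes.

## 2 Mathematical preliminaries

Logarithms are natural, and $x_+=\max\{x,0\}$. For a vector $a$, $\|a\|_0$ is the number of its non-zero entries, and $\|a\|_1,\|a\|_2$ are the usual norms.

We work on a finite tree whose nodes $h$ are sequences of messages. The root is $\emptyset$, the children of $h$ are written $hm$, and all leaves have depth $\ell$. A *kernel* $q$ assigns to each internal node a distribution $q_h$ of the next message. It generates a random path $h_0,\dots,h_\ell$, whose law is denoted by $Q$. We write $\mathbb E_q$ for the expectation over one message at a fixed node, $\mathbb E_Q$ for the expectation over the path, and $\sum_t$ for a sum over its steps.

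For a function $F$ on the tree, let $\Delta F=F(hm)-F(h)$. Then

$$\Delta(F^2)=(\Delta F)^2+2F(h)\,\Delta F. \tag{1}$$

In particular, a $Q$-submartingale with values in $[0,1]$ satisfies $\mathbb E_Q\sum_t(\Delta F)^2\le1$.

Total variation distance and relative entropy are denoted by $\mathrm{TV}$ and $\mathrm{KL}$. We use the standard inequality

$$Q(E)\log\frac1{P(E)}\le \mathrm{KL}(Q\|P)+\log2 . \tag{2}$$

## 3 Problem formulation

An $n$-party *protocol* consists of a tree, a kernel $p$ that is positive on its edges, a speaker $i(h)\in\{1,\dots,n\}$ at each internal node, and an output $f(h)\in\{0,1\}$ at each leaf. A party may speak any number of times.

At a node $h$, the adversary first decides whether to corrupt the speaker. An uncorrupted speaker then draws its message from $p_h$. If the speaker has been corrupted, now or earlier, the adversary chooses the child of $h$. Let $\chi\in\{0,1\}^n$ indicate the corrupted parties, so that the control cost is $\|\chi\|_0$.

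Let $N\ge2$ bound $n$, $\ell$ and the message length. We assume the following access to the protocol.

$(A_1)$ Given a node $h$, an oracle returns $i(h)$ and a fresh sample from $p_h$, or returns $f(h)$ if $h$ is a leaf.

**Problem 1.** Given $\varepsilon\in(0,1/4]$, find efficient adversaries $\mathcal A_0,\mathcal A_1$ with $\|\chi\|_0=O_\varepsilon(\sqrt n)$ such that, for every protocol, some $\mathcal A_b$ makes the output equal to $b$ with probability at least $1-\varepsilon$. ◁

Throughout, we put

$$\eta=\varepsilon^2/4,\qquad L=\log(1/\eta).$$

**Remark 1.** This is the model of [12]. The bit $b$ cannot be prescribed, as the subtree $a=1$ of Example 1 shows. For efficient public-coin protocols, the oracle in $(A_1)$ is itself efficient. Protocols with private coins are treated in Section 5.2. ◁

## 4 General analysis of adaptive corruption as sparse control

We first relax the decision to corrupt. We then introduce a Bellman equation and approximate its solution.

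### 4.1 Equivalence between the $L^0$ and $L^1$ problems

A *relaxed control* has a state $\theta\in[0,1]^n$, which starts at $0$. At a node $h$ with speaker $i$, it chooses a level $\bar\theta\in[\theta_i,1]$ and a message distribution $\nu$, both functions of $h$. The law of the message and the new value of $\theta_i$ are

$$q_h=(1-\bar\theta)p_h+\bar\theta\nu,\qquad \theta_i'=1-(1-\bar\theta)\frac{p_h(m)}{q_h(m)}. \tag{3}$$

The other coordinates do not change. The *associated adversary* corrupts an uncorrupted speaker with probability $(\bar\theta-\theta_i)/(1-\theta_i)$, and lets a corrupted speaker draw from $\nu$.

**Theorem 1.** *Under the associated adversary, the transcript has law $Q$. Given the current transcript $h$, the indicators $\chi_i$ are independent, with means $\theta_i(h)$. Consequently, for every terminal cost $g$,*

$$\inf_{\text{adversaries}}\mathbb E\big[\|\chi\|_0+g(h_\ell)\big]=\inf_{\text{relaxed controls}}\mathbb E\big[\|\theta(h_\ell)\|_1+g(h_\ell)\big].$$

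**Proof.** The claim about the indicators holds at the root. Suppose that it holds at $h$. After the corruption decision, $\chi_i$ has mean $\bar\theta$ and is still independent of the other indicators. The message has law $p_h$ if $\chi_i=0$ and law $\nu$ if $\chi_i=1$, regardless of the other indicators. Its law is therefore $q_h$, and Bayes' rule gives the claim at $hm$.

This proves the first two assertions and the inequality "$\le$". Conversely, every adversary is a mixture of deterministic ones, and a deterministic adversary is a relaxed control with levels in $\{0,1\}$. □

Next, let $W=W(h,m)\ge1$ be arbitrary weights, and define

$$Z=\mathbb E_pW,\qquad q_h=\frac{p_hW}{Z},\qquad c(h)=\mathbb E_q\big[(1-1/W)^2\big]. \tag{4}$$

Since $q_h\ge p_h/Z$, this kernel is produced by the relaxed control

$$\bar\theta=\max\{\theta_i,\,1-1/Z\},\qquad \nu=\frac{q_h-(1-\bar\theta)p_h}{\bar\theta}, \tag{5}$$

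where $\nu=p_h$ if $\bar\theta=0$. The running cost $c$ controls its sparsity.

**Lemma 1.** *For every $\Lambda>0$, the adversary associated with (5) satisfies*

$$\Pr\Big[\|\chi\|_0>\sqrt{n(9\Lambda+L)}+\sqrt{nL}\Big]\le Q\Big(\sum_tc(h_t)>\Lambda\Big)+2\eta .$$

**Proof.** Put $\pi=1-1/Z$ and $s^2=\mathrm{Var}_q(1/W)$. Since $\mathbb E_q[1/W]=1/Z$, we have $c=\pi^2+s^2$. By (3),

$$\theta_i'-\bar\theta=(1-\bar\theta)Z\,(1/Z-1/W).$$

This has mean zero under $q$, and variance at most $s^2$ because $(1-\bar\theta)Z\le1$.

The second derivative of $e^{\theta^2}$ is less than $18$ on $[0,1]$, and $\bar\theta^2\le\theta_i^2+\pi^2$. Hence

$$\mathbb E_qe^{\theta_i'^2}\le e^{\bar\theta^2}+9s^2\le e^{\theta_i^2+9c(h)} .$$

Iterating gives $\mathbb E_Q\exp\big(\|\theta(h_\ell)\|_2^2-9\sum_tc\big)\le1$. By Markov's inequality, except with probability $\eta$,

$$\|\theta(h_\ell)\|_1^2\le n\|\theta(h_\ell)\|_2^2\le n\Big(9\sum_tc+L\Big).$$

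Finally, Theorem 1 and Hoeffding's inequality give $\|\chi\|_0\le\|\theta(h_\ell)\|_1+\sqrt{nL}$, except with probability $e^{-2L}\le\eta$. □

### 4.2 Approximation of the value function

For $x>0$, define

$$W^0(x)=\max\{1,1/x\},\qquad W^1(x)=\max\{1,x\},\qquad \varphi=W^1-W^0 .$$

The function $\varphi$ is increasing, concave and continuously differentiable, and $|\varphi''(x)|\le2/x^3$ for $x\ne1$. Moreover, $W^1=xW^0$ and

$$D(x)\triangleq x\varphi'(x)=e^{|\log x|}=W^0W^1=W^0+W^1-1. \tag{6}$$

Our value function $V$ is defined backward by

$$\mathbb E_p\,\varphi\Big(\frac{V(hm)}{V(h)}\Big)=0,\qquad V=f+\eta(1-f)\ \text{ at the leaves}. \tag{7}$$

Since $\varphi(x)=\min_{w\ge1}(w^2x-2w+1)$, this is the Bellman equation

$$V(h)=\min_{w(\cdot)\ge1}\frac{\mathbb E_p[w(m)^2V(hm)]}{\mathbb E_p[2w(m)-1]} .$$

Equation (7) says that the weights $W^0$ and $W^1$ have the same normalizer. The two path laws that they define then have likelihood ratio $V(h_\ell)/V(\emptyset)$, which separates the two outputs.

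A direct evaluation of (7) nests $\ell$ expectations. We avoid this by policy iteration, lowering the terminal condition gradually.

For a positive function $U$ on the tree, put $x=U(hm)/U(h)$ and

$$r(h)=-\mathbb E_p\varphi(x),\quad S(h)=\mathbb E_pD(x),\quad \rho=\frac rS,\quad R_h(m)=\frac{p_h(m)D(x)}{S(h)}. \tag{8}$$

We use $R$ for both this kernel and its path law. The defect of $U$ is

$$e(U)=\max_h\ \mathbb E_R\Big[\sum_{t=|h|}^{\ell-1}\rho(h_t)\ \Big|\ h\Big].$$

Let $g_j=f+\max\{\eta,(19/20)^j\}(1-f)$ and $U_0\equiv1$. With $R$ and $\rho$ computed from $U_j$, define $U_{j+1}=U_jz_j$, where

$$z_j(h)=\frac{\mathbb E_R\,z_j(hm)}{1+\rho(h)},\qquad z_j=\frac{g_{j+1}}{g_j}\ \text{ at the leaves}. \tag{9}$$

Thus $U_j=g_j$ at the leaves. The next estimate does not depend on $\ell$, which is the source of efficiency.

**Lemma 2.** *Suppose that $U_j$ has $r\ge0$ at every internal node, and that*

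$$\beta\triangleq e(U_j)+\max(1-g_{j+1}/g_j)\le1/10 .$$

*Then $1-\beta\le z_j\le1$, the function $U_{j+1}$ also has $r\ge0$, and $e(U_{j+1})\le3\beta^2$.*

**Proof.** Write $z=z_j$, and mark the quantities (8) for $U_{j+1}$ by a tilde. Unrolling (9) gives

$$z(h)=\mathbb E_R\Big[\frac{g_{j+1}}{g_j}(h_\ell)\prod_{t=|h|}^{\ell-1}\frac1{1+\rho(h_t)}\ \Big|\ h\Big]. \tag{10}$$

The product lies between $1-\sum_t\rho$ and $1$, so $1-\beta\le z\le1$.

Fix an internal node $h$, and put $\xi=z(hm)/z(h)$ and $v(h)=\mathbb E_R(\Delta z)^2$. Then $\tilde x=x\xi$. By (9),

$$\mathbb E_p\big[\varphi(x)+D(x)(\xi-1)\big]=-r+S\rho=0 .$$

Concavity and Taylor's formula give

$$0\le\varphi(x)+D(x)(\xi-1)-\varphi(x\xi)\le\frac{(\xi-1)^2}{x(1-\beta)^3}\le\frac{D(x)(\Delta z)^2}{(1-\beta)^5}.$$

Taking expectations, we obtain $0\le\tilde r\le Sv/(1-\beta)^5$.

Let $\kappa=D(x\xi)/D(x)$. By (6), $|\log\kappa|\le|\log\xi|$, so

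$$1-\beta\le\kappa\le\frac1{1-\beta},\qquad |\kappa-1|\le\frac{|\Delta z|}{1-\beta}.$$

In particular $\tilde S\ge(1-\beta)S$, and therefore

$$0\le\tilde\rho\le(1-\beta)^{-6}v\le2v. \tag{11}$$

It remains to sum $v$ under the new kernel $\tilde R_h=R_h\kappa/\mathbb E_R\kappa$. Put $\zeta=z-(1-\beta)\in[0,\beta]$. Since $\mathbb E_R\Delta z=\rho z\ge0$, identity (1) gives $\mathbb E_R\Delta(\zeta^2)\ge v$. Also $|\Delta(\zeta^2)|\le2\beta|\Delta z|$. Hence

$$\mathbb E_{\tilde R}\Delta(\zeta^2)=\frac{\mathbb E_R[\kappa\,\Delta(\zeta^2)]}{\mathbb E_R\kappa}\ge(1-\beta)\Big(v-\frac{2\beta v}{1-\beta}\Big)=(1-3\beta)v .$$

From any starting node, the sum of $v$ along an $\tilde R$-path thus has expectation at most $\beta^2/(1-3\beta)$. With (11), this gives $e(U_{j+1})\le2\beta^2/(1-3\beta)\le3\beta^2$. □

**Theorem 2.** *Every $U_j$ satisfies $r\ge0$ and $\eta\le U_j\le1$. For $J=\lceil20L\rceil+\lceil4L\rceil$, we have $U_J=f+\eta(1-f)$ at the leaves, and*

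$$e(U_J)\le\eta^4/20,\qquad 1-\eta^4/20\le z_J\le1 .$$

**Proof.** The function $U_0$ has $r=0$, and $19/20\le g_{j+1}/g_j\le1$. If $e(U_j)\le1/20$, Lemma 2 applies and gives $e(U_{j+1})\le3/100$. By induction, it applies at every step.

Since $z_j\le1$, we have $U_j\le1$. Since $r\ge0$, every internal node has a child with $x\le1$. Following such children to a leaf shows that $U_j\ge\eta$.

For $j\ge\lceil20L\rceil$, the terminal condition equals $f+\eta(1-f)$. Then $\beta=e(U_j)$ in Lemma 2, and $e(U_{j+1})\le3e(U_j)^2\le\frac3{20}e(U_j)$. The remaining claims follow. □

## 5 Characterization of efficient adaptive attacks

We now turn $U_J$ into an attack, and then remove assumption $(A_1)$ when one-way functions do not exist.

### 5.1 The feedback map

Let $U=U_J$ and $x=U(hm)/U(h)$. For $b\in\{0,1\}$, define $Z^b,q^b,c^b$ by (4) with the weights $W^b(x)$. The kernel $q^0$ favors messages that lower $U$, and $q^1$ favors messages that raise it. Let $P$ be the honest path law.

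**Lemma 3.** *The following statements hold.*

(a) *$Q^1(E)\le Q^0(E)/\eta+\eta$ for every set $E$ of leaves.*

(b) *$Q^b(f\ne b)\le\sqrt\eta+\eta$ for at least one $b$.*

(c) *$Q^b(\sum_tc^b>48L)\le2\eta$ for both $b$.*

(d) *$\mathrm{KL}(Q^0\|P)\le\eta^{-2}$.*

**Proof.** Put $\gamma=r/Z^0\ge0$. Since $r=Z^0-Z^1$ and $W^1=xW^0$,

$$x\,q^0_h(m)=(1-\gamma)\,q^1_h(m). \tag{12}$$

Thus $\mathbb E_{q^0}\Delta U=-\gamma U$, so $1-U$ is a $Q^0$-submartingale and

$$\mathbb E_{Q^0}\sum_t(\Delta U)^2\le1. \tag{13}$$

Also $S=Z^0+Z^1-1\le2Z^0$, so $\gamma\le2\rho\le2e(U)\le1/2$.

We first show that the sum of $\gamma$ is small under $Q^0$. Let $z=z_J$, $\beta=\eta^4/20$ and $A=\mathbb E_{Q^0}\sum_t(\Delta z)^2$. By (9), $\mathbb E_p[D\,\Delta z]=rz$. Dividing by $Z^0$ and using $D=W^0W^1$ gives

$$\gamma z=\mathbb E_{q^0}\Delta z+\mathbb E_{q^0}\big[(x-1)_+\Delta z\big]. \tag{14}$$

Since $(x-1)_+\le|\Delta U|/\eta$, inequality (13) and Cauchy–Schwarz yield

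$$\mathbb E_{Q^0}\sum_t(x-1)_+|\Delta z|\le\sqrt A/\eta .$$

Sum (1) along the path for $F=z-(1-\beta)\in[0,\beta]$, and use (14) with $\gamma z\ge0$. This gives $\beta^2\ge A-2\beta\sqrt A/\eta$, and hence $\sqrt A\le3\beta/\eta$. Summing (14) now gives

$$\mathbb E_{Q^0}\sum_t\gamma\le\frac{\beta+3\beta/\eta^2}{1-\beta}\le\eta^2. \tag{15}$$

(a) Define a measure on the leaves by $Q^*=(U(h_\ell)/U(\emptyset))\,Q^0$. By (12), $Q^*\le Q^1$. By (15), its total mass is

$$1-\frac{\mathbb E_{Q^0}\sum_t\gamma U}{U(\emptyset)}\ge1-\eta .$$

Hence $Q^1(E)\le Q^*(E)+\eta$. Since $Q^*\le Q^0/\eta$, the claim follows.

(b) If $U(\emptyset)\le\sqrt\eta$, then $Q^0(f=1)\le\mathbb E_{Q^0}U(h_\ell)\le\sqrt\eta$. Otherwise,

$$Q^1(f=0)\le Q^*(f=0)+\eta\le\frac{\eta}{U(\emptyset)}+\eta\le\sqrt\eta+\eta .$$

(c) Let $H(h)=\frac12\mathbb E_{q^0}(1-\sqrt x)^2$. Both $(1-x)_+^2$ and $x(1-1/x)_+^2$ are at most $4(1-\sqrt x)^2$. With (12) and $\gamma\le1/2$, this gives $c^0\le8H$ and $c^1\le16H$.

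Since $\mathbb E_{q^0}x\le1$, we have $\mathbb E_{q^0}\sqrt x\le1-H\le e^{-H}$. Therefore

$$\mathbb E_{Q^0}\Big[\sqrt{U(h_\ell)}\,\exp\sum_tH\Big]\le1 .$$

As $U\ge\eta$, Markov's inequality gives $Q^0(\sum_tH>3L)\le\eta^2$. By (a), this event has $Q^1$-probability at most $2\eta$.

(d) Relative entropy is at most the chi-square divergence, so

$$\mathrm{KL}(q^0_h\|p_h)\le\frac{\mathbb E_p(W^0-1)^2}{(Z^0)^2}\le\mathbb E_{q^0}(W^0-1)^2\le\frac{\mathbb E_{q^0}(\Delta U)^2}{\eta^2}.$$

The chain rule and (13) complete the proof. □

We can now solve Problem 1.

**Theorem 3.** *Assume $(A_1)$ and let $\varepsilon\in(0,1/4]$. There are oracle adversaries $\mathcal A_0,\mathcal A_1$ that always run in time $(N/\varepsilon)^{O(\log^2(1/\varepsilon))}$, always corrupt at most $32\sqrt{n\log(2/\varepsilon)}$ parties, and have the following properties for every protocol.*

(i) *For some $b$, the output under $\mathcal A_b$ equals $b$ with probability at least $1-\varepsilon$.*

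(ii) *For both $b$ and every set $E$ of leaves with $P(E)\le\delta<1$, the execution under $\mathcal A_b$ ends in $E$ with probability at most $\varepsilon+2\eta^{-3}/\log(1/\delta)$.*

**Proof.** Call the adversary associated with (5) and the weights $W^b(x)$ the *exact adversary*. Its transcript has law $Q^b$. By Lemma 1 with $\Lambda=48L$ and Lemma 3(c), except with probability $4\eta$ it corrupts at most

$$(\sqrt{433}+1)\sqrt{nL}\le32\sqrt{n\log(2/\varepsilon)}$$

parties.

Lemma 5 in Appendix A simulates the exact adversary in the stated time, with total variation error at most $\eta$. Let $\mathcal A_b$ run this simulation, and give up if it would exceed the budget. Then, for every $E$,

$$\Pr[\text{the execution under }\mathcal A_b\text{ ends in }E]\le Q^b(E)+5\eta .$$

Since $\sqrt\eta+6\eta\le\varepsilon$, part (i) follows from Lemma 3(b). Part (ii) follows from Lemma 3(a), Lemma 3(d) and (2). □

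**Remark 2.** The order of the budget cannot be improved. In the majority protocol, draw the $n$ honest bits in advance. An adversary with $k$ corruptions fails whenever more than $n/2+k$ of them oppose it. The usual lower bound on binomial tails then requires $k=\Omega(\sqrt{n\log(1/\varepsilon)})$, for large $n$ and $2^{-n}\le\varepsilon\le1/4$. ◁

### 5.2 Equivalence between resilience and one-way functions

An *efficient protocol* has $n$ parties that run in time polynomial in $n$ and hold independent private random tapes. They communicate only by broadcast, with no setup. The speaker and the output are polynomial-time functions of the transcript.

Adversaries are now polynomial-size circuits. They may corrupt any party at any time, read its tape, and send arbitrary strings on its behalf. The protocol is *$k$-resilient* if there is $\varepsilon_0>0$ such that, for every adversary corrupting at most $k(n)$ parties and all large $n$, neither output has probability above $1-\varepsilon_0$. One-way functions are also understood to be secure against polynomial-size circuits.

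We use the following theorem of Impagliazzo and Luby [14]. Suppose that one-way functions do not exist. Let $F_n$ be a polynomial-time function of a uniform string $X$ of polynomial length, and let $s$ be a polynomial. Then there are polynomial-size randomized circuits $I_n$ such that, for infinitely many $n$,

$$\mathrm{TV}\big((X,F_n(X)),\ (I_n(F_n(X)),F_n(X))\big)\le1/s(n). \tag{16}$$

**Theorem 4.** *Let $k(n)<n$ and $k(n)/\sqrt n\to\infty$. A $k$-resilient efficient protocol exists if and only if one-way functions exist.*

**Proof.** Sufficiency uses a classical construction, which is given in Appendix B. For necessity, suppose that one-way functions do not exist. Fix an efficient protocol and $\varepsilon\in(0,1/4]$. By padding, assume that all messages have the same length and that $\ell$ is a power of two.

Let $P$ be the honest transcript law. For a prefix $h$ of positive probability, let $p_h$ be the conditional law of the next message. Given $h$, the tapes are independent, and each is uniform among those consistent with its owner's messages. The same holds for the uncorrupted parties under any adversary that reads no tapes, even given that adversary's coins. An uncorrupted speaker therefore still draws from $p_h$.

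Let $F_n$ map a uniform $t\in\{0,\dots,\ell-1\}$ and all the tapes to the first $t$ messages. Apply (16) with $s(n)\ge\ell n^2$, and consider only those $n$ for which it holds. For any $h$, define a distribution $\hat p_h$ as follows: obtain tapes from $I_n(h)$, and return message number $|h|+1$ of the execution that they generate.

The kernel $\hat p$ defines a protocol $\hat\Pi$, with path law $\hat P$, for which a polynomial-size circuit implements $(A_1)$ exactly. Put $d(h)=\mathrm{TV}(p_h,\hat p_h)$, with $d(h)=1$ if $h$ has honest probability zero. By (16),

$$\mathrm{TV}(P,\hat P)\le\mathbb E_P\sum_td(h_t)\le n^{-2}.$$

Thus the event $E=\{\sum_td(h_t)>1/n\}$ has $\hat P(E)\le2/n$.

Apply Theorem 3 to $\hat\Pi$. Some $\mathcal A_b$ forces $b$ in $\hat\Pi$ with probability at least $1-\varepsilon$, and ends in $E$ with probability at most $\varepsilon+o(1)$.

Run the same adversary, with the same oracle $\hat p$, against the real protocol. Couple the two executions so that, while they agree, they separate at a node $h$ with probability at most $d(h)$. The probability of separating at a step $t$ with $\sum_{u\le t}d(h_u)\le1/n$ is at most $1/n$. Any other separation implies that the execution of $\hat\Pi$ ends in $E$.

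The real output therefore equals $b$ with probability at least $1-2\varepsilon-o(1)$, for infinitely many $n$. The adversary has polynomial size, and corrupts at most $k(n)$ parties for large $n$. Since $\varepsilon$ is arbitrary, the protocol is not $k$-resilient. □

**Example 2 (Revisited).** Consider (7) for Example 1, with $\eta$ fixed and $n\to\infty$. Let $V_a$ be the value after party 1 announces $a$. In the subtree $a=0$, before any flag, the recursion tends to $dV/ds=1-V$ with $V(0)=\eta$, where $s$ is the expected number of remaining flags. Hence $V_0\to(1+2\eta)/3$.

Since $\varphi(1/x)=-\varphi(x)$, we have $V_1=\eta/V_0$ and $V(\emptyset)=\sqrt\eta$. For small $\eta$, this gives $V_0\approx1/3$ and $V_1\approx3\eta$. The value function thus ranks the two subtrees in the opposite order to the honest mean. The weights $W^1$ select $a=0$ with probability $1-O(\sqrt\eta)$, and then increase the rate of flags. ◁

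## 6 Conclusions

We have treated adaptive corruption as a sparse control problem and derived an attack from its $L^1$ relaxation and a Bellman equation. The attack applies to any number of turns and any message length. It uses the optimal order of corruptions, and runs in polynomial time for every fixed error. It follows that one-way functions are exactly what efficient broadcast protocols need to resist $\omega(\sqrt n)$ adaptive corruptions. For inverse-polynomial error our running time is quasi-polynomial, and we do not know whether it can be made polynomial.

## Appendix A: Monte Carlo implementation

A procedure *$\alpha$-computes* $U_j$ if, at every node $h$, it returns $\hat U\in[\eta,1]$ with $\mathbb E|\hat U-U_j(h)|\le\alpha$. Every call uses fresh randomness. We always take $\alpha\le\eta$.

Suppose that such a procedure is available, and let $\omega$ be one of $W^0(x),W^1(x),D(x)$. This quantity lies in $[1,1/\eta]$ and is $\eta^{-2}$-Lipschitz in each of $U_j(h)$ and $U_j(hm)$. Substituting estimates gives $\hat\omega\in[1,1/\eta]$ with mean error at most $2\alpha/\eta^2$. We obtain two operations, each using $O(\alpha^{-2})$ calls.

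- *Averaging.* The mean of $\hat\omega$ over $\lceil\alpha^{-2}\rceil$ samples from $p_h$ estimates $\mathbb E_p\omega$ with mean error at most $3\alpha/\eta^2$.
- *Sampling.* Draw $m$ from $p_h$ and accept it with probability $\eta\hat\omega$. The accepted law is proportional to $p_h\,\mathbb E\hat\omega$, so it is within $2\alpha/\eta^2$ of $p_h\omega/\mathbb E_p\omega$ in total variation. Returning the last draw after $\lceil1/(\alpha\eta)\rceil$ rejections raises this bound to at most $3\alpha/\eta^2$.

**Lemma 4.** *For $\alpha\le\eta$, the function $U_J$ can be $\alpha$-computed in time $(N/\eta)^{O(J^2)}\alpha^{-O(J)}$.*

**Proof.** Suppose that $U_j$ is $\alpha_j$-computed. We estimate $z_j(h)$ from (10). Sampling produces a path whose law is within $3\ell\alpha_j/\eta^2$ of that of an $R$-path from $h$. Each factor in the product equals

$$\frac1{1+\rho}=\min\Big\{1,\frac{Z^0+Z^1-1}{2Z^0-1}\Big\},\qquad Z^b=\mathbb E_pW^b(x).$$

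The right side is 1-Lipschitz in each of $Z^0,Z^1\ge1$. Averaging therefore estimates each factor, within $[0,1]$, with mean error at most $6\alpha_j/\eta^2$.

One path thus gives a number in $[0,1]$ whose mean is within $9\ell\alpha_j/\eta^2$ of $z_j(h)$. Average over $\lceil\alpha_j^{-2}\rceil$ paths, multiply by an estimate of $U_j(h)$, and clip to $[\eta,1]$. Carrying out arithmetic and coin tosses to $O(\log(N/\alpha_j))$ bits adds at most $\alpha_j$ to the error. This $\alpha_{j+1}$-computes $U_{j+1}$, with

$$\alpha_{j+1}=12\ell\alpha_j/\eta^2,$$

using $O(\ell\alpha_j^{-4})$ calls to the preceding level.

Take $\alpha_j=\alpha(\eta^2/(12\ell))^{J-j}$. Since $U_0\equiv1$, the total time is $(N/\alpha_0)^{O(J)}$. □

**Lemma 5.** *The exact adversary can be simulated in time $(N/\varepsilon)^{O(\log^2(1/\varepsilon))}$, so that the joint law of the transcript and the corruptions changes by at most $\eta$ in total variation.*

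**Proof.** Write $W=W^b(x)$ and $Z=Z^b$, and put

$$y_i=-\log(1-\theta_i),\qquad u=(y_i-\log Z)_+,\qquad v=(\log Z-y_i)_+ .$$

By (3) and (5), the exact adversary acts as follows.

1. It corrupts an uncorrupted speaker with probability $1-e^{-v}$.
2. A corrupted speaker draws from the law proportional to $p_h(W-e^{-u})$, whose normalizer is $Z\bar\theta$.
3. After the message $m$, it replaces $y_i$ by $u+\log W(h,m)$.

The simulation $\alpha$-computes $U_J$ and substitutes estimates for $Z$ and $W$. The logarithm is 1-Lipschitz on $[1,\infty)$, so errors in step 3 accumulate additively. Along any fixed transcript, $\hat u$ and $\hat v$ have mean error at most $5\ell\alpha/\eta^2$.

Put $\tau=\eta/(4\ell)$ and $T=\lceil1/(\eta\tau^2)\rceil$. Step 2 is simulated by at most $T$ rejection trials, with acceptance probability $\eta(\hat W-e^{-\hat u})$. If all are rejected, the last draw is sent.

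The total variation error is at most the sum of the expected one-step errors along the exact execution, with the estimates computed on the side. At each node, the contributions are as follows.

- Step 1 contributes at most $5\ell\alpha/\eta^2$.
- By Theorem 1, the probability that the speaker is corrupted while $\bar\theta<\tau$ is at most $\tau$.
- If $\bar\theta\ge\tau$, an exact trial accepts with probability at least $\eta\tau$. So $T$ exact trials all fail with probability at most $\tau$.
- Each simulated trial can be coupled with an exact one, with mean probability of disagreement at most $7\ell\alpha/\eta^2$.

The total is at most $\ell(2\tau+12T\ell\alpha/\eta^2)$. For $\alpha=\eta^3/(48T\ell^2)$ this equals $3\eta/4$, which leaves room for rounding. Since $\alpha=(\eta/\ell)^{O(1)}$ and $J=O(\log(1/\varepsilon))$, Lemma 4 gives the stated time. □

## Appendix B: A resilient protocol from one-way functions

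We use the majority of many commit-and-reveal coins [1, 4, 7], and include the argument for adaptive corruption for completeness.

One-way functions give a pseudorandom generator $G:\{0,1\}^n\to\{0,1\}^{3n}$ [13]. Each party $i$ first broadcasts a uniform string $\sigma_i\in\{0,1\}^{3n}$. Following Naor [18], a commitment to a bit $a$ is $(G(s_i)\oplus a\sigma_i)_{i\le n}$, with independent uniform seeds $s_i$. It is opened by revealing $a$ and the seeds.

For any fixed strings $\sigma_i$, commitments to 0 and to 1 are computationally indistinguishable. At least one $\sigma_i$ is sent honestly. Hence, except with probability $n2^{-n}$, some $\sigma_i$ is not of the form $G(s)\oplus G(s')$, and no commitment opens to both bits. We condition on this event.

The protocol runs $2n^3+1$ phases. In each phase, the parties not yet disqualified commit to fresh uniform bits in increasing order of index, and open them in decreasing order. The first invalid opening disqualifies its sender and ends the phase with result 0. Otherwise, the result is the XOR of the bits. The output is the majority of the results.

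We define a *virtual result* for each phase. Suppose that $j$ is the first party to open while uncorrupted. Take the XOR of its bit, the bits opened before it, and the bits committed by the parties of smaller index, counting a commitment with no valid opening as 0. If there is no such $j$, take a fresh uniform bit. Some party is never corrupted, so the true and virtual results differ only in phases with a disqualification. There are fewer than $n$ such phases.

Fix a phase and a party $j$, and condition on the execution before $j$ commits. The bits of the parties of smaller index are then constants. Given $j$'s commitment, a polynomial-size circuit can simulate the execution until $j$ is corrupted, the phase ends, or $j$ is due to open. It thereby determines whether $j$ is the first uncorrupted opener, and which bits were opened before. By indistinguishability, this case contributes negligibly to the bias of the virtual result.

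Summing over $j$, each virtual result has negligible bias given the earlier phases. The virtual results are therefore negligibly close to independent uniform bits. The output can differ from their majority only if their margin is at most $2n$, which has probability $O(n^{-1/2})$. Each output thus has probability $1/2+o(1)$ against any $n-1$ adaptive corruptions. □
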